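\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\sP}{\mathscr P}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Multi-phase operators with power-law hopping]{Green's function estimates for multi-phase quasi-periodic operators with power-law hopping, and purely absolutely continuous spectrum in higher dimensions}
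\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove polynomial Green's function estimates for quasi-periodic operators on $\Z^d$ with $b\ge2$ phases, a fixed trigonometric potential and a typical small power-law hopping. They give dynamical localization, and H\"older and absolute continuity of the density of states. By Aubry duality, the Schr\"odinger operator on $\Z^b$, $b\ge3$, with a typical weak, finitely differentiable quasi-periodic potential has purely absolutely continuous spectrum for every phase. On $\Z^2$ the same holds away from the band center.
\end{abstract}
\maketitle

\section{Introduction}

This paper studies the quasi-periodic (QP) operators
\begin{equation}\label{model}
(H(\theta)\psi)(n)=v(\theta+\omega n)\psi(n)+\sum_{m\in\Z^d}W(n-m)\psi(m),\qquad n\in\Z^d.
\end{equation}
Here $d\ge1$, $b\ge2$, the phase $\theta$ lies in $\T^b$, the frequency $\omega\in\T^{bd}$ is a $b\times d$ matrix, and $v$ is a non-constant real trigonometric polynomial on $\T^b$. With $\la n\ra=1+|n|$, the hopping is
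\begin{equation}\label{hop}
W(0)=0,\qquad W(n)=\ep\big(\phi(n)+\lambda\,\xi_n\la n\ra^{-\alpha}\big)\quad(n\ne0).
\end{equation}
The sequence $\phi$ is arbitrary subject to $\phi(-n)=\overline{\phi(n)}$ and $|\phi(n)|\le\la n\ra^{-\alpha}$. The parameters $\xi_n=\xi_{-n}$ are otherwise independent and uniformly distributed in $[-1,1]$, and $\ep^{10}\le\lambda\le1$. So $W$ is a typical perturbation of a given power-law hopping, and the perturbation may be much weaker than the hopping. The Aubry dual of \eqref{model} acts on $\ell^2(\Z^b)$ by
\begin{equation}\label{dual}
(\tilde H(x)f)(l)=\sum_{l'}\hat v(l')f(l+l')+V(x+\omega^Tl)f(l),\qquad V(x)=\sum_nW(n)e^{2\pi in\cdot x},
\end{equation}
where $x\in\T^d$. For $v=2\sum_i\cos2\pi\theta_i$ this is the Schr\"odinger operator $\Delta+V$ on $\Z^b$, with a weak QP potential of finite smoothness.

Much is known when there is one phase. Eliasson \cite{Eli92} proved that weak analytic QP potentials in dimension one have purely absolutely continuous (a.c.) spectrum, and Cai \cite{Cai22} treated finitely differentiable ones. Shi and Wen \cite{SW24}, using ideas of Berti and Bolle \cite{BB13}, obtained Green's function estimates for power-law hopping and cosine type $v$. They deduced localization, H\"older continuity of the integrated density of states (IDS), and absence of eigenvalues for the dual. Later work on power-law hopping covers the cosine \cite{CLSW26} and monotone potentials \cite{CSW26}. General analytic $v$ with short-range hopping is treated in \cite{CSZ26,LWYZ26}. In all these papers the equation $v=E$ has finitely many solutions.

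For $b\ge2$ the solutions form a hypersurface, and a resonant block can contain a large number of resonances. Localization was proved by Bourgain and Goldstein \cite{BG00} on $\Z$, by Bourgain, Goldstein and Schlag \cite{BGS02} on $\Z^2$, and by Bourgain \cite{Bou07} and Jitomirskaya, Liu and Shi \cite{JLS20} on $\Z^d$. These proofs rest on subharmonicity or on Cartan's estimate, whose loss is exponential in the number of resonances. Sub-exponential hopping can absorb this loss \cite{Shi22,Liu22}, but power-law hopping cannot. For the same reason, the regularity obtained for the IDS is weaker than H\"older \cite{GS01,Liu22}. On the dual side, Bourgain \cite{Bou05} constructed extended states for analytic potentials. For trigonometric polynomial potentials in the continuum, Karpeshina, Parnovski and Shterenberg \cite{KPS} proved that the a.c.\ spectrum contains a half-line, leaving open whether it is pure.

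We remove the need for Cartan's estimate. To our knowledge, this gives the first localization theorem for power-law hopping with several phases, and the first proof of purely a.c.\ spectrum for a class of finitely smooth, non-separable QP potentials in dimension greater than one.

\subsection{Main results}
Call $E\in\R$ \emph{curved} if $\{v=E\}$ has a regular point with non-zero Gaussian curvature. Call $E$ \emph{admissible} if it is curved, or lies outside the range of $v$, or is the maximum or minimum of $v$ and is attained at a single non-degenerate critical point. Admissible energies form an open set.

\begin{rem}\label{examples}
For $v=2\sum_{i\le b}\cos2\pi\theta_i$, every energy is admissible if $b\ge3$, and every $E\ne0$ is admissible if $b=2$. For $v=a_1\cos2\pi\theta_1+a_2\cos2\pi\theta_2$ with $a_1>a_2>0$, every energy is admissible. See the Appendix.
\end{rem}

\begin{thm}\label{green}
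There are $\alpha_0,c,C>0$, depending only on $v$ and $d$, with the following property. Let $\alpha\ge\alpha_0$, let $I$ be a compact interval of admissible energies, and let $0<\ep\le\ep_0(v,d,\alpha,I)$. For any $\phi,\lambda$ as above there is a set $\Omega$ of pairs $(\omega,\xi)$, of product measure at least $1-\ep^{1/(5\alpha)}$, on which the following holds. For every $E\in I$ and $0<\eta<\ep$, the vector $G=(H(\theta)-E-i\eta)^{-1}\delta_0$ satisfies
\[
\|G\|\le\eta^{-1/2},\qquad \|\mathbf 1_{\{|n|>\eta^{-C/\alpha}\}}G\|\le\eta
\]
for all $\theta$ outside a set of measure at most $\eta^{c}$.
\end{thm}

In the next three theorems the assumptions are the same and $(\omega,\xi)\in\Omega$.

\subsubsection{Localization}
\begin{thm}\label{loc}
For all $n\in\Z^d$, with the supremum taken over Borel functions,
\begin{equation}\label{sdl}
\int_{\T^b}\sup_{|g|\le\mathbf 1_I}|\la\delta_n,g(H(\theta))\delta_0\ra|\,d\theta\le C_\ep\la n\ra^{-c\alpha}.
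\end{equation}
For a.e.\ $\theta$, the spectrum of $H(\theta)$ in $I$ is pure point, with a basis of eigenfunctions that are $O(\la n\ra^{-c\alpha/2})$.
\end{thm}

\subsubsection{Regularity of the IDS}
Let $\nu(B)=\int\la\delta_0,\mathbf 1_B(H(\theta))\delta_0\ra\,d\theta$ be the density of states measure.
\begin{thm}\label{ids}
The restriction of $\nu$ to $I$ is absolutely continuous, and $\nu(J)\le C_\ep|J|^{c}$ for every interval $J\subset I$.
\end{thm}

\subsubsection{Purely absolutely continuous spectrum}
\begin{thm}\label{ac}
For every $x\in\T^d$, the spectrum of $\tilde H(x)$ in $I$ is purely absolutely continuous. If all energies in $I$ are curved, the spectrum contains $I$.

In particular, for $b\ge3$ the operator $\Delta+V(x+\omega^Tl)$ on $\ell^2(\Z^b)$ has purely absolutely continuous spectrum for every $x$.
\end{thm}

\begin{rem}
Apart from admissibility, no energies are removed. However, the hopping is typical and not arbitrary: we do not know how to take $\lambda=0$. The set $\Omega$ has no arithmetic description, and we do not compute $\alpha_0$. The band center of $\Z^2$, where the Fermi curve consists of straight lines, is not covered.
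\end{rem}

\subsection{Ideas of the proof and new ingredients}
The main task is a polynomial Wegner estimate for all energies at once. We compare two independent phases $\theta,\theta'$ and show that some $\xi_n$ moves their eigenvalues at different speeds. Auxiliary parameters have been used in this way by Chan \cite{Chan}, Chulaevsky \cite{Chu}, and Chulaevsky and Sodin \cite{CS}. They vary $v$, which shifts eigenvalues at first order but destroys the Laplacian in the dual model. Here $v$ is fixed.

A coefficient $W(n)$ shifts a localized eigenvalue only at second order, by an amount governed by the Green's functions at the phases $\theta\pm\omega n$. The new idea is to use the Fermi surface as a probe. We choose $n$ so that $\theta+\omega n$ is near a simple pole of the Green's function which the other three phases do not share. This requires no bound on the number of resonances in the blocks at $\theta$ and $\theta'$. Such a pole survives at every energy and every scale, because a curved surface can be translated into a thin set in very few ways (Lemma \ref{nest}).

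Several tools are borrowed. The patching of local inverses follows \cite{BB13,SW24}. The elimination of frequencies and the resonance-free annuli come from \cite{BG00,Bou05,Bou07}. Following an isoenergetic surface through all scales is the theme of \cite{KPS}, where it is done by a different method. The use of a Sard type argument on finite volume eigenvalues goes back to \cite{GS11}.

\subsection{Structure of the paper}
After fixing notation in \S\ref{not}, we collect tools in \S\ref{pre}. The induction is carried out in \S\ref{main}. Theorems \ref{loc}, \ref{ids} and \ref{ac} are proved in \S\ref{sloc}, \S\ref{sids} and \S\ref{sac}.

\section{The notation}\label{not}
\begin{itemize}
\item $|\cdot|$ is the sup norm, or the induced distance on a torus. $\La_N=\{n\in\Z^d:|n|\le N\}$, and $D(\theta,t)$ is the complex polydisc with center $\theta$ and radius $t$.
\item $\|f\|$ is the $\ell^2$ norm and $\|f\|_a=\sum\la n\ra^a|f(n)|$. Thus $\|f\|_0$ is the $\ell^1$ norm. Inner products are linear in the second entry. We put $\beta=\alpha-d-1$.
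\item Fix $k\ge2$ such that at every point some derivative of $v$ of order between $1$ and $k$ is non-zero. If a real function $F$ is close enough to $v-E$ in $C^k$ on a cube, van der Corput's sublevel estimate gives on that cube
\begin{equation}\label{sub}
\mes\{|F|<\eta\}\le C\eta^{1/k}.
\end{equation}
\item We choose integers $1\ll C_0\ll C_1\ll\dots\ll C_5$ in this order, depending on $v,d$, and put
\[
K=bd+b+2,\qquad\rho=C_3C_5^K,\qquad\kappa=(10bk\rho)^{-1}.
\]
Then $\alpha$ is taken large, and finally $\ep$ small.
\item In \S\S\ref{pre}--\ref{main}, an exponent written $C$ or $c$ depends on $v,d$ but not on the $C_i$. An exponent $O(1)$ may depend on the $C_i$ but not on $\alpha$. Multiplicative constants may also depend on $\alpha$ and $I$.
\item The scales are
\[
N_0=\lfloor\ep^{-1/(4\alpha)}\rfloor,\quad N_{j+1}=N_j^\rho,\quad T_{-1}=1,\quad T_j=N_{j+1}^{C_0},\quad \tau_j=T_j^{-d-3}.
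\]
A site $n\neq0$ has \emph{level} $i$ if $T_{i-1}\le|n|<T_i$.
\end{itemize}

\section{Preliminaries}\label{pre}

\subsection{Local inverses}
Fix $E$. A \emph{local inverse of order $j$} at a real or complex phase $\theta$ is a vector $r$ supported in $\La_{N_j}$ (in $\{0\}$ if $j=0$) such that
\[
\|r\|_0\le N_j^\alpha,\qquad\|(H(\theta)-E)r-\delta_0\|_0\le\tfrac23 .
\]
It is also a local inverse of any higher order. We call $\theta$ \emph{$(j,t)$-good} if there is a holomorphic family of local inverses of order $j$ on $D(\theta,t)$.

\begin{lem}[Patching]\label{patch}
Let $X\subset\Z^d$ be finite and $N=N_j$. Suppose that a local inverse of order $j$ is given at $\theta+\omega n$ for every $n\in X$. Then there is a linear map $\cG$, defined on vectors $g$ supported in $X$, with the following properties. The vector $\cG g$ is supported within distance $N$ of $X$, $\|\cG g\|_0\le4N^\alpha\|g\|_0$, and
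\[
(H(\theta)-E)\cG g=g+e,\quad e|_X=0,\quad\sum_m\Big(1+\frac{\dist(m,\supp g)}{N^3}\Big)^\beta|e(m)|\le3\|g\|_0 .
\]
\end{lem}
\begin{proof}
Translation gives vectors $r_n$ with $(H(\theta)-E)r_n=\delta_n-h_n$ and $\|h_n\|_0\le2/3$. For $|m-n|>N^2$ we have $|h_n(m)|\le CN^\alpha|m-n|^{-\alpha}$. Hence
\begin{equation}\label{wt}
\sum_m\Big(1+\frac{|m-n|}{N^3}\Big)^\beta|h_n(m)|\le\tfrac23(1+N^{-1})^\beta+CN^{\alpha-2\beta}\le\tfrac34 .
\end{equation}
So the matrix $h$ with columns $h_n$ has norm at most $3/4$ in the weighted $\ell^1$ space of the statement. Put $f=\sum_{l\ge0}(\mathbf 1_Xh)^lg$ and $\cG g=\sum f(n)r_n$. Then $e=-\mathbf 1_{X^c}hf$, and the bounds follow.
\end{proof}

\subsection{Isolated phases}
We call $\theta$ \emph{isolated in $\La_S$} if $\theta+\omega n$ is $(i,N_{i+1}^{-C_2})$-good for every $n\in\La_S\setminus\{0\}$, where $i$ is the level of $n$.

\begin{lem}\label{iso}
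Let $\theta$ be isolated in $\La_S$. There are a vector $\varphi$ and a scalar $F_S$, holomorphic wherever the chosen local inverses are, such that $\varphi(0)=1$ and
\begin{equation}\label{phi}
\|\varphi-\delta_0\|_{\beta-\alpha/4}\le\tfrac14,\qquad(H-E)\varphi=F_S\delta_0+e,\qquad e|_{\La_S}=0,\quad\|e\|_\beta\le1 .
\end{equation}
Put $F^{(0)}=v-E$ and $F^{(j)}=F_{N_j}$ for $j\ge1$. For any choices of local inverses and $S\ge N_j$:
\begin{enumerate}
\item[(a)] The derivatives of $F_S-F^{(j)}$ at $\theta$ of orders $0,\dots,k+30b^2$ are at most $N_j^{-\alpha}$. If $\theta$ is real, then $|\im F_S(\theta)|\le S^{-3\alpha/2}$.
\item[(b)] Wherever $|F^{(j)}|\ge N_j^{-\alpha/4}$, there is a holomorphic local inverse $r$ of order $j$ with $\|r\|_d\le2N_j^{\alpha/4}$ and $\|(H-E)r-\delta_0\|_d\le N_j^{-1}$.
\item[(c)] If $j\ge1$, $\theta$ is real and $\re F^{(j)}(\theta)=0$, there is no local inverse of order $j$ at $\theta$.
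\end{enumerate}
\end{lem}
\begin{proof}
Repeat the previous construction on $X=\La_S\setminus\{0\}$ with the weight $\la m\ra^\beta$. The column $h_n$ still has norm at most $\frac34\la n\ra^\beta$. For $n$ of level $i\ge1$ this follows from \eqref{wt}, since $|n|\ge N_i^{C_0}$. For level $0$ it follows from $|h_n(m)|\le N_0^\alpha|W(m-n)|$, $m\ne n$. Also $r_n(0)=0$ and $\|r_n\|_{\beta-\alpha/4}\le CN_0^\alpha\la n\ra^\beta$. Since $\|W\|_\beta\le C\ep$, the vector $\varphi=\delta_0-\cG(\mathbf 1_XW)$ satisfies \eqref{phi}, and $|F_S-F^{(0)}|\le C\ep$.

(a) Let $\varphi',F_{S'},e'$ come from any such construction with $S'\ge S$. As $H(z)^*=H(\bar z)$, we can evaluate $\la\varphi'(\bar z),(H(z)-E)\varphi(z)\ra$ in two ways. This gives
\[
|F_S(z)-\overline{F_{S'}(\bar z)}|\le|\la\varphi',e\ra|+|\la e',\varphi\ra|\le S^{-2\beta+\alpha/4}\le S^{-3\alpha/2}.
\]
The bound on $\im F_S$ follows. It also follows that $|F_S-F^{(i)}|\le2N_i^{-3\alpha/2}$ on $D(\theta,N_{i+1}^{-C_2})$ if $N_i\le S\le N_{i+1}$. Apply Cauchy's estimates and sum over $i\ge j$.

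(b) Take $r=\mathbf 1_{\La_{N_j}}\varphi/F^{(j)}$, or $r=\delta_0/F^{(0)}$ if $j=0$.

(c) Pairing $(H-E)r-\delta_0$ with $\varphi$ would give $1\le N_j^\alpha|F^{(j)}(\theta)|+\frac23$. This contradicts (a).
\end{proof}

\subsection{Semi-algebraic sets}
A subset of a product of a torus and a box is \emph{semi-algebraic of degree at most $B$} if it is determined by the signs of at most $B$ real polynomials of degree at most $B$. A torus coordinate $x$ enters through $\cos2\pi x$ and $\sin2\pi x$. The number of variables will always be bounded in terms of $b,d$. We use two standard facts.
\begin{enumerate}
\item[(S1)] A set defined from such sets by a fixed first order formula has degree at most $B^C$. It has at most $B^C$ connected components, and they are path connected \cite{BPR}, \cite[Chapter 9]{Bou05}.
\item[(S2)] If a semi-algebraic set $S\subset\T^a$ has dimension less than $a$, its $t$-neighborhood has measure at most $B^Ct$ \cite{Won}.
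\end{enumerate}
We often apply (S2) to $\partial S$. It shows that passing to the $t$-neighborhood increases $\mes S$ by at most $B^Ct$, and that $\mes S\le B^Ct$ if $S$ contains no cube of side $t$.

The next two lemmas are variants of \cite[Lemmas 1.18 and 1.20]{Bou07}.

\begin{lem}\label{tuples}
Let $S_z\subset\T^a$ be a semi-algebraic family of degree $B$, with $\mes S_z\le\eta$ for all $z$. If the parameter $z$ has fewer than $p$ coordinates, then $\mes\bigcup_z(S_z)^p\le B^C\eta^{1/a}$.
\end{lem}
\begin{proof}
Each $S_z$ lies within $\eta^{1/a}$ of $\partial S_z$. The set $\bigcup_z(\partial S_z)^p$ has dimension less than $p(a-1)+p$. Apply (S2).
\end{proof}

\begin{lem}[Elimination]\label{elim}
Let $p\le K$, and let $S\subset\T^{bd}\times(\T^b)^p$ have degree $B$ and measure at most $\eta$, where $\log(1/\eta)\le B$. Let $1=M_0\le L_1\le M_1\le\dots\le L_p\le M_p$. The set of $\omega$ such that $(\omega,\omega n_1,\dots,\omega n_p)\in S$ for some $L_l\le|n_l|\le M_l$ has measure at most
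\[
\sum_{l=1}^p(BM_{l-1})^CL_l^{-1}+(BM_p)^C\eta^c .
\]
\end{lem}
The proof is in the Appendix.

\subsection{A level crossing estimate}
\begin{lem}\label{cross}
Let $A(t)$, $|t|\le1$, be a $C^2$ family of Hermitian $D\times D$ matrices with $\|A'\|,\|A''\|\le C$. Let $0<\delta,\gamma<1$. The set of $t$ for which some unit vector $\Psi$ satisfies $\|A(t)\Psi\|\le\delta$ and $|\la\Psi,A'(t)\Psi\ra|\ge\gamma$ has measure at most $CD\delta^{1/2}\gamma^{-2}$.
\end{lem}
\begin{proof}
Let $f(x)=\sqrt{x^2+\delta}$, and let $\Pi$ be the spectral projection of $A$ onto $[-\delta^{1/2},\delta^{1/2}]$. In an eigenbasis of $A$,
\[
(\tr f(A))''=\tr(f'(A)A'')+\sum_{i,l}\frac{f'(\lambda_i)-f'(\lambda_l)}{\lambda_i-\lambda_l}|A'_{il}|^2\ge-CD+c\delta^{-1/2}\|\Pi A'\Pi\|^2 ,
\]
because $f$ is convex. Since $|(\tr f(A))'|\le CD$, we get $\int\|\Pi A'\Pi\|^2dt\le CD\delta^{1/2}$. We may assume $\gamma\gg\delta^{1/2}$. On the set in question $\|(1-\Pi)\Psi\|\le\delta^{1/2}$, so $\|\Pi A'\Pi\|\ge\gamma/2$.
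\end{proof}

\section{Quantitative Green's function estimates}\label{main}

Fix $E\in I$. A phase $\theta\in\T^b$ is \emph{$0$-regular} if $|v(\theta)-E|\ge N_0^{-\alpha/4}$. We put $r^0=\delta_0/(v-E)$ and $Q_0=(v-E)^2$. For $j\ge1$ and $N=N_j$, let $r^j$ be the vector supported in $\La_N$ that minimizes
\[
\sum_{|n|\le N^2}\la n\ra^{2d}\Big(N^{-2\alpha}|r(n)|^2+|((H(\theta)-E)r-\delta_0)(n)|^2\Big),
\]
and let $Q_j>0$ be the determinant of the quadratic part. We call $\theta$ \emph{$j$-regular} if the minimum is at most $(4\sum_n\la n\ra^{-2d})^{-1}$. In that case Cauchy--Schwarz and the decay of $W$ give
\begin{equation}\label{reg}
\|r^j\|_0\le\tfrac12N_j^\alpha,\qquad\|(H(\theta)-E)r^j-\delta_0\|_0\le\tfrac12+N_j^{-1}.
\end{equation}
Let $R_j(E)$ be the set of phases that are not $j$-regular. By Cramer's rule, $Q_j$ and $Q_jr^j$ are polynomials of degree at most $N_j^C$, trigonometric in $(\omega,\theta)$. So $R_j(E)$ is a semi-algebraic family in $(\omega,E)$ of degree $N_j^C$. These objects involve $W(n)$ only for $|n|\le2N_j^2$.

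The induction statement is
\[
\sP_j:\qquad\text{for every $E\in I$, the set $R_j(E)$ contains no cube of side $N_j^{-\kappa\alpha}$.}
\]
For fixed $\xi$ it is a semi-algebraic condition on $\omega$. By (S2) it implies
\begin{equation}\label{mesR}
\mes R_j(E)\le N_j^{-\kappa\alpha/2}\qquad(E\in I).
\end{equation}
After removing measure $CN_0^{-1}$, we assume throughout that
\begin{equation}\label{dc}
|\omega n|\ge N_0^{-1}\la n\ra^{-d-1},\qquad|l\cdot\omega e_1|\ge N_0^{-1}\la l\ra^{-b-1}\qquad(0\ne n\in\Z^d,\ 0\ne l\in\Z^b).
\end{equation}
In particular $|\omega n|\ge10\tau_i$ for $0<|n|\le T_i$.

\begin{thm}\label{ind}
Outside a set of $(\omega,\xi)$ of measure $CN_0^{-1}$, the statement $\sP_j$ holds for all $j\geq0$.
\end{thm}

\subsection{The initial steps}
The statement $\sP_0$ follows from \eqref{sub}. By the choice of $\kappa$, to prove $\sP_{j+1}$ it suffices to show
\begin{equation}\label{goal}
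\mes R_{j+1}(E)\le CN_j^{-\alpha/(4k)}\qquad(E\in I).
\end{equation}
We may cover $I$ by finitely many short intervals. If $I$ misses the range of $v$, all $R_j(E)$ are empty. The minimum of $v$ is treated like the maximum. Two cases remain.

\emph{Bulk:} for every $E\in I$, some piece of $\{v=E\}$ is a graph over $s=(\theta_2,\dots,\theta_b)$ with invertible Hessian, uniformly in $E$. We can use this direction because the Gauss map is open near a point of non-zero curvature.

\emph{Edge:} $I$ is a short interval around $\max v$.

Near the edge the Fermi surface can be very small or empty. The next lemma finds the level at which it becomes visible. A \emph{seed of level $i$} is a real zero of $\re F^{(i)}$ with two properties. First, $|\partial_1\re F^{(i)}|\ge\tau_i^6$ there. Second, the Hessian of the zero set, viewed as a graph over $s$, has all singular values at least $\tau_i^6$ there.

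\begin{lem}\label{seed}
For every $E\in I$ there is $i_0\in\{0,1,\dots,\infty\}$ such that:
\begin{enumerate}
\item[(a)] for $i<i_0$ there is a point $z_i\in\T^b$ such that every $\theta\in\T^b$ with $|\theta-z_i|\ge\tau_i$ is $(i,\tau_i^3)$-good;
\item[(b)] if $i_0<\infty$, there is a seed of level $i_0$ within $\tau_i/2$ of $z_i$ for all $i<i_0$;
\item[(c)] \eqref{goal} holds for $j\le i_0$.
\end{enumerate}
\end{lem}
\begin{proof}
In the bulk take $i_0=0$. Then (c) follows from Lemma \ref{iso}(b) and \eqref{sub}.

At the edge, let $z_0$ be the maximum point of $v$ and $\mu_0=v(z_0)-E$. We construct $F^{(l)}$ on $D(z_{l-1},\tau_{l-1}^3)$, a critical point $z_l$ of $\re F^{(l)}$, and its value $\mu_l$, such that
\begin{equation}\label{well}
|z_l-z_{l-1}|+|\mu_l-\mu_{l-1}|\le N_{l-1}^{-\alpha/2},\qquad\mu_l-\re F^{(l)}(\theta)\asymp|\theta-z_l|^2
\end{equation}
for real $\theta$ with $|\theta-z_{l-1}|\le\tau_{l-1}^4$. For $l=0$ the second relation holds on $\T^b$.

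Suppose this is done for $l\le i$, with $\mu_l\le\tau_l^{10}$ for all these $l$. Given $\theta$ with $|\theta-z_i|\ge\tau_i^4$, let $l$ be the first index with $|\theta-z_l|\ge\tau_l^4$. By \eqref{well},
\begin{equation}\label{out}
|F^{(l)}(\theta)|\ge c\max(\tau_l^8,|\theta-z_i|^2).
\end{equation}
The gradient of $F^{(l)}$ is bounded, so Lemma \ref{iso}(b) gives (a) at level $i$. By (a) and \eqref{dc}, $z_i$ is isolated in $\La_{N_{i+1}}$, and $F^{(i+1)}$ is defined on $D(z_i,\tau_i^3)$. By Lemma \ref{iso}(a), its real part is uniformly concave and is $N_i^{-\alpha}$-close to $\re F^{(i)}$ in $C^2$. This yields \eqref{well} for $l=i+1$.

Let $i_0$ be the first $i$ with $\mu_i>\tau_i^{10}$. If $i_0\ge1$ is finite, then $\mu_{i_0}\le2\tau_{i_0-1}^{10}$. So for any finite $i_0$, the zero set of $\re F^{(i_0)}$ is a closed convex surface of size $\asymp\mu_{i_0}^{1/2}$ around $z_{i_0}$. Its point with outer normal $e_1$ is a seed. This proves (b).

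For (c), apply Lemma \ref{iso}(b) and \eqref{out}. They show that $R_{j+1}(E)$ lies in the set where $|\theta-z_{j-1}|<\tau_{j-1}^4$ and $|F^{(j)}|<N_j^{-\alpha/4}$; the first condition is absent for $j=0$. Now use \eqref{sub}.
\end{proof}

\subsection{Removal of frequencies}
Fix $\xi$ and $j$, and put
\begin{equation}\label{lengths}
N=N_j,\qquad L_l=N^{C_3C_5^{l-1}},\qquad M_l=L_l^{100C_4}\qquad(1\le l\le K).
\end{equation}
Note that $M_K\le N_{j+1}$. In this subsection we consider only frequencies that satisfy $\sP_j$.

\begin{lem}\label{annulus}
Outside a set of $\omega$ of measure $N^{-1}$, for every $\theta\in\T^b$ and $E\in I$ there is $l\le K$ such that $\theta+\omega n$ is $j$-regular whenever $L_l\le|n|\le M_l$.
\end{lem}
\begin{proof}
The family $R_j(E)-\theta$ has $K-1$ parameters $(\omega,\theta,E)$. By Lemma \ref{tuples} and \eqref{mesR}, the union $U$ of its $K$-th powers has measure at most $N^{-\kappa\alpha/(3b)}$. Apply Lemma \ref{elim} to $\T^{bd}\times U$.
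\end{proof}

For $T\in\{T_j,L_1^2,\dots,L_K^2\}$ put
\begin{equation}\label{zt}
\zeta=T^{-C_1},\qquad t=\zeta^{7b^2}.
\end{equation}
Let $Z=Z_{j,T}(E)$ be the $t$-neighborhood of $R_j(E)\cup\{|\nabla_\theta Q_j|>Q_j/t\}$.

\begin{lem}\label{thick}
We have $\mes Z\le N^Ct$, and every $\theta\notin Z$ is $(j,t^2)$-good.
\end{lem}
\begin{proof}
On a coordinate line, $|Q_j'/Q_j|$ is at most $N^C$ divided by the distance to the nearest of at most $N^C$ complex zeros. Together with \eqref{mesR} and (S2), this bounds $\mes Z$.

Let $\theta\notin Z$. On the real cube of radius $t$ around $\theta$, we have $Q_j\asymp Q_j(\theta)$ and \eqref{reg}. So the trigonometric polynomials
\[
Q_j,\qquad N^{-\alpha}Q_jr^j,\qquad Q_j\big((H-E)r^j-\delta_0\big)
\]
are bounded there by $CQ_j(\theta)$, the last two in $\ell^1$. By Bernstein's growth inequality they are bounded by $CQ_j(\theta)$ on $D(\theta,N^{-C}t)$. On $D(\theta,t^2)$ they therefore differ from their values at $\theta$ by at most $N^CtQ_j(\theta)$. Hence $r^j$ is a holomorphic local inverse there.
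\end{proof}

A \emph{cap} is a set $\{(P(s),s):|s-s_0|\le\zeta^b\}\subset\T^b$, where $P$ is a real polynomial of degree at most $28b^2$ that satisfies, on this cube,
\[
|\nabla P|\le\zeta^{-1},\qquad|\nabla P(s)-\nabla P(s')|\ge\zeta|s-s'|.
\]
Let $\cD=\cD_{j,T}(E)$ consist of $0$ and all $y\in\T^b$ for which there are a cap $\mathcal C\subset Z$ and a sign $\sigma$ with $\sigma\mathcal C+y\subset Z$.

\begin{lem}\label{nest}
Outside a set of $\omega$ of measure $N^{-1}$, we have $\omega n\notin\cD-\cD$ for all $E\in I$ and $T_{j-1}\le|n|\le T$.
\end{lem}
\begin{proof}
Fix $\omega$ and $E$, and let $\sigma=+$. Restrict the center of $\mathcal C$ and the vector $y$ to cubes of side $\zeta^b/10$. There are $C\zeta^{-2b^2}$ choices of these cubes. For each choice, the pairs $(\mathcal C,y)$ with $\mathcal C\subset Z$ and $\mathcal C+y\subset Z$ form a semi-algebraic set with at most $N^C$ components.

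Join two pairs in one component by a path. Call their polynomials $P,\tilde P$ and the difference of their vectors $w=(w_1,w')$. Along the path the caps stay in $Z$. So the region between the graphs of $P$ and $\tilde P$, over the cube of radius $\frac34\zeta^b$ around $s_0$, lies in $Z$. The same argument applies to the translated caps. By the triangle inequality,
\[
\int_{|s-s_0|\le\zeta^b/2}|w_1+P(s-w')-P(s)|\,ds\le2\mes Z .
\]
The integrand is the modulus of a polynomial of bounded degree. Its value and gradient at $s_0$ are therefore at most $C\zeta^{-b^2}\mes Z$. The two conditions on $P$ now give $|w|\le C\zeta^{-b^2-2}\mes Z$. The case $\sigma=-$ is the same.

Thus $\cD$ is covered by $N^C\zeta^{-2b^2}$ cubes of side $N^Ct\zeta^{-b^2-2}$. By \eqref{zt}, each coordinate projection of $\cD-\cD$ has measure at most $N^C\zeta$. Apply Lemma \ref{tuples} with $a=1$, $p=2$, $z=E$ to the union of the first two projections. This is where $b\geq2$ is used. We get
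\[
\mes\bigcup_{E\in I}(\cD-\cD)\le N^C\zeta .
\]
This union is a semi-algebraic family in $\omega$ of degree $N^C$, because $\zeta$ and $t$ enter only as coefficients. For $j\ge1$, Lemma \ref{elim} bounds the excluded measure by $N^{C-C_0}+T^C\zeta^c$. For $j=0$ the union does not depend on $\omega$, and the excluded measure is at most $CT^dN^C\zeta$.
\end{proof}

\subsection{Choice of a point on the Fermi surface}
Assume $\sP_i$ and the conclusions of Lemma \ref{nest} for all $i\le j$. Fix $E$ with $i_0<j$, and let $L$ be one of the lengths \eqref{lengths}. From now on $t$ denotes the number \eqref{zt} for $T=L^2$.

\begin{lem}\label{select}
Let $m\in\La_{2L}$ and $(y_1,\sigma_1)=(-\omega m,+)$. Let $(y_l,\sigma_l)\in\T^b\times\{\pm\}$ be arbitrary for $l=2,3,4$. There is $\theta^*\in\T^b$ such that each $x_l=y_l+\sigma_l\theta^*$ satisfies one of the following.
\begin{enumerate}
\item[(A)] $x_l+\omega n$ is $(j,t^2/2)$-good for all $n\in\La_{10L}$.
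\item[(B)] For some $m_l\in\La_{10L}$, all points of $D(x_l+\omega m_l,t^2/2)$ are isolated in $\La_{20L}$, with one holomorphic choice of local inverses.
\end{enumerate}
For $l=1$, (B) holds with $m_1=m$, and $\re F_{20L}(\theta^*)=0$.
\end{lem}
\begin{proof}
Put $T_i'=T_i$ for $i<j$ and $T_j'=L^2$. For $i_0\le i\le j$, let $\zeta_i,t_i,Z_i,\cD_i$ be the objects attached to $(i,T_i')$. For $i<i_0$ and a given $l$, put $\cD_i=\{y:|y+\sigma_lz_i-z_i|\le2\tau_i\}$. By Lemma \ref{nest} and \eqref{dc},
\begin{equation}\label{sep}
\omega n\notin\cD_i-\cD_i\qquad\text{for }T_{i-1}\le|n|\le T_i',\quad0\le i\le j .
\end{equation}

\emph{Assigning an index to each site.} Fix $l$. Let $B_j=\La_{10L}$ and $B_{i-1}=\{n\in B_i:y_l+\omega n\in\cD_i\}$. By \eqref{sep}, $B_{i-1}$ has diameter less than $T_{i-1}$. If $B_{-1}$ is empty, give the index $i$ to the sites of $B_i\setminus B_{i-1}$; this will be case (A). Otherwise $B_{-1}$ is a single point $m_l$. We then give each $n$ with $0<|n-m_l|\le20L$ the level of $n-m_l$ as its index; this will be case (B). In both cases at most $C(T_i')^d$ sites have index $i$, and they satisfy
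\begin{equation}\label{notD}
y_l+\omega n\notin\cD_i .
\end{equation}
For $l=1$ we have $0\in\cD_i$ for all $i$, so $m_1=m$.

\emph{Choosing the point.} We will stay within $g^{20}$ of the seed, where $g=\tau_{i_0}^6$. By Lemma \ref{seed} and \eqref{notD}, sites of index $i<i_0$ then have $(i,\tau_i^3)$-good phases.

Start from the seed, and suppose that we have reached a real zero of $\re F^{(i)}$, with $i_0\le i\le j$. By Lemma \ref{iso}(a), the seed conditions hold there with $g/2$ in place of $g$. Over a cube of radius $\zeta_i\le g^{40}$, the zero set is thus a graph whose derivatives of order $p\le30b^2$ are at most $Cg^{-2p}$. Its Taylor polynomial $P$ of degree $28b^2$ approximates it within $t_i^3$. The zero set lies in $R_i(E)$, by Lemma \ref{iso}(c) or by the definition of $R_0$. So the graph of $P$ over any subcube of radius $\zeta_i^b$ is a cap contained in $Z_i$.

Let $n$ be a site of index $i$ for some $l$. By \eqref{notD}, the semi-algebraic set
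\[
\{s:\ y_l+\omega n+\sigma_l(P(s),s)\in Z_i\}
\]
contains no such subcube. Its measure is therefore at most $N_i^C\zeta_i^b$. The union of these sets over $n$ and $l$ has measure less than $\zeta_i^{b-1}$. Choose $s$ outside it and move to $(P(s),s)$. By Lemma \ref{thick}, all sites of index $i$ now have $(i,t_i^2)$-good phases. Taking $l=1$, we see that the new point is isolated in $\La_{N_{i+1}}$, or in $\La_{20L}$ if $i=j$. By Lemma \ref{iso}(a), a further move of at most $2t_i^3$ along $e_1$ reaches a zero of $\re F^{(i+1)}$, or of $\re F_{20L}$ if $i=j$.

Stage $i$ moves the point by at most $\frac12\zeta_i^{1/2}$, and $\zeta_{i+1}^{1/2}\le t_i^3$. So all later moves reduce the radius $t_i^2$ by at most $4t_i^3$. The final point is $\theta^*$.
\end{proof}

\subsection{The proof of Theorem \ref{ind}: from $\sP_j$ to $\sP_{j+1}$}
Assume $\sP_0,\dots,\sP_j$, and remove the frequencies in Lemmas \ref{annulus} and \ref{nest}. By Lemma \ref{seed}(c) we need only consider energies with $i_0<j$. Let $(L,M)$ be one of the pairs \eqref{lengths}, and put
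\[
N=N_j,\qquad\delta=M^{-\alpha/2},\qquad\gamma=N^{-4\alpha}.
\]
Let $\mathcal R(E)$ be the set of $\theta$ such that
\begin{enumerate}
\item[(i)] $\theta+\omega n$ is $j$-regular for $L\le|n|\le M$;
\item[(ii)] some unit vector $\psi$ supported in $\La_M$ satisfies $\|(H(\theta)-E)\psi\|\le\delta$.
\end{enumerate}

\medskip\noindent\textbf{Step 1: If (i) holds and (ii) fails, then $\theta$ is $(j+1)$-regular.}
The operator $(H-E)\mathbf 1_{\La_M}$ is bounded below by $\delta$ on $\ell^2(\La_M)$. Passing to the adjoint, we find $u\in\ell^2(\Z^d)$ with $\|u\|\le\delta^{-1}$ and $(H-E)u=\delta_0$ on $\La_M$. For $M/4\le|m|\le3M/4$, apply Lemma \ref{patch} to $g=\delta_m$ and $X=\{L\le|n|\le M-N\}$. It gives
\[
|u(m)|=|\la e,u\ra|\le C(N^3/M)^\beta\delta^{-1}\le M^{-\alpha/4}.
\]
Put $r=\mathbf 1_{\La_{M/2}}u$, so that $(H-E)r-\delta_0=[H,\mathbf 1_{\La_{M/2}}]u$. Each term of the commutator contains either one of the small values $u(m)$ or a hop of length at least $M/4$. Hence $\|(H-E)r-\delta_0\|_d\le M^{C-\alpha/4}$, while $\|r\|_d\le M^{C+\alpha/2}$. This proves the claim.

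By Lemma \ref{annulus}, $R_{j+1}(E)$ is covered by the $K$ sets $\mathcal R(E)$. It remains to show that $\mes(\mathcal R(E)^2)\le N^{-\alpha/(2k)}$.

\medskip\noindent\textbf{Step 2: The effect of one hopping coefficient.}
We use the test sites
\[
\cN=\{100Lpe_1:\ p\in\Z,\ L^{C_4}\le p\le2L^{C_4}\}\subset\La_{M^{1/50}} .
\]
By \eqref{dc} and the Erd\H os--Tur\'an--Koksma inequality, since $C_4\gg C_1$,
\begin{equation}\label{equi}
\text{every cube of side $t^3$ contains $\omega n$ for at least $L^{d+1}$ sites $n\in\cN$.}
\end{equation}
Put $a_n=\ep\lambda\la n\ra^{-\alpha}\ge N^{-55\alpha}\la n\ra^{-\alpha}$. Then $\la\psi,(\partial_{\xi_n}H)\psi\ra=a_nc_n(\psi)$, where $c_n(\psi)=2\re\la\psi,\psi(\cdot+n)\ra$.

Let $\theta\in\mathcal R(E)$, with $\psi$ as in (ii). Write $\psi=\psi_0+\psi_1$ with $\psi_0=\mathbf 1_{\La_{2L}}\psi$. Lemma \ref{patch} with $g=\delta_m$ and $X=\{L\le|n|\le M\}$ gives
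\begin{equation}\label{tail}
|\psi_1(m)|\le N^{4\alpha}(|m|^{-\beta}+\delta).
\end{equation}
In particular $\|\psi_0\|\ge1/2$.

For $n\in\cN$, apply Lemma \ref{patch} at the phases $\theta\pm\omega n$, with $X=\La_{10L}$, $g=\psi_0$ and the local inverses $r^j$. We obtain vectors $u_n^\pm$, supported in $\La_{11L}$, with $\|u_n^\pm\|_0\le N^{2\alpha}$ and
\begin{equation}\label{un}
(H(\theta\pm\omega n)-E)u_n^\pm=\psi_0+e,\qquad|e(m)|\le N^{4\alpha}|m|^{-\beta}\mathbf 1_{|m|>10L}.
\end{equation}
Pairing with $\psi(\cdot\pm n)$ gives
\[
\la\psi_0,\psi(\cdot\pm n)\ra=-\la e,\psi_0(\cdot\pm n)\ra-\la e,\psi_1(\cdot\pm n)\ra+O(N^{2\alpha}\delta).
\]
By \eqref{tail} and \eqref{un}, both $\la e,\psi_1(\cdot\pm n)\ra$ and $\la\psi_1,\psi_1(\cdot+n)\ra$ are at most $N^{8\alpha+O(1)}(|n|^{-\alpha}L^{-\alpha}+\delta)$. On the support of $\psi_0(\cdot\pm n)$ we have $e=W*u_n^\pm$. Since $L\ge N^{C_3}$, we conclude that
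\begin{equation}\label{Y}
|c_n(\psi)-Y_n|\le\tfrac18a_n\gamma,\qquad Y_n=-2\re\sum_\pm\sum_{m,m'}\overline{u_n^\pm(m)}\,W(m\pm n-m')\psi_0(m').
\end{equation}

Now regard $(\theta,E,\psi_0)$ as free data. The vectors $u_n^\pm$ do not depend on the test variables $(\xi_{n'})_{n'\in\cN}$. Since $|m-m'|\le13L$, the only test variable in $Y_n$ is $\xi_n$. The function $Y_n$ is affine in $\xi_n$ with slope $-2a_n\chi_n$, where
\[
\chi_n=\re\la u_n^++u_n^-,\psi_0\ra .
\]
Primes will denote the same objects for a second phase $\theta'\in\mathcal R(E)$.

\medskip\noindent\textbf{Step 3: The two slopes differ.}
We claim that for all $(\theta,\theta')\in\mathcal R(E)^2$ outside a set of measure $N^{O(1)-\alpha/k}$,
\begin{equation}\label{differ}
|\chi_n-\chi_n'|\ge\gamma\quad\text{for at least $L^{d+1}$ sites }n\in\cN .
\end{equation}

Divide $\T^{2b}$ into cubes of side about $t^3$. For each cube, with center $(\theta_c,\theta_c')$, and each $m\in\La_{2L}$, apply Lemma \ref{select} with signs $(+,-,+,-)$ and
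\[
y_2=2\theta_c+\omega m,\qquad y_3=\theta_c'-\theta_c-\omega m,\qquad y_4=\theta_c'+\theta_c+\omega m .
\]
For $(\theta,\theta')$ in the cube, put $q_0=\theta^*-\omega m-\theta$ and
\[
(x_1(q),x_2(q),x_3(q),x_4(q))=(\theta+q,\ \theta-q,\ \theta'+q,\ \theta'-q).
\]
Then $x_1(q_0)=x_1$ and $|x_l(q_0)-x_l|\le Ct^3$. Let $f_l(q)=1$ in case (A), and $f_l(q)=F_{20L}(x_l(q)+\omega m_l)$ in case (B). These functions are bounded and holomorphic on $D(q_0,t^2/4)$. By Lemma \ref{iso}(a), $|f_1(q_0)|\le L^{-\alpha}$.

Remove the pairs $(\theta,\theta')$ for which $|f_l(q_0)|<N^{-\alpha}$ for some $m$ and some $l\ge2$. For these $l$, the point $x_l(q_0)$ is a translate of $2\theta$ or of $\theta'\mp\theta$. So by Lemma \ref{iso}(a) and \eqref{sub}, the total removed measure is at most $N^{O(1)-\alpha/k}$.

Take a remaining pair in $\mathcal R(E)^2$, and let $m$ be a maximum point of $|\psi_0|$. Put $g_1=g_2=\psi_0$ and $g_3=g_4=\psi_0'$. We construct holomorphic vectors $U_l(q)$ with
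\begin{equation}\label{U}
\|U_l\|_0\le N^{2\alpha},\qquad\|(H(x_l(q))-E)U_l-f_lg_l\|_0\le L^{-\alpha/2}.
\end{equation}
In case (A), take $U_l=\cG g_l$ with $X=\La_{10L}$. In case (B), take $X=(m_l+\La_{20L})\setminus\{m_l\}$ and $u=\cG(\mathbf 1_Xg_l)$, using the local inverses from (B). Then $u(m_l)=0$ and
\[
(H-E)u=g_l-s_l\delta_{m_l}+e,\qquad|s_l|\le CL^d,\quad\|e\|_0\le L^{-3\alpha/4}.
\]
Put $U_l=f_lu+s_l\varphi$, where $\varphi$ is the vector \eqref{phi} translated to $m_l$. This gives \eqref{U}.

For $l=1$ and $q=q_0$, pair the last equation with $\varphi$. Since $u(m)=0$, we get $s_1=\la\varphi,\psi_0\ra+O(L^{-\alpha/2})$. Moreover $|\la\varphi,\psi_0\ra|\ge\frac34|\psi_0(m)|$, by \eqref{phi} and the choice of $m$. Therefore $|\la\psi_0,U_1(q_0)\ra|\ge cL^{-d}$.

Consider the holomorphic function
\[
\Phi(q)=\sum_{l=1,2}\la g_l,U_l\ra\prod_{l'\ne l}f_{l'}-\sum_{l=3,4}\la g_l,U_l\ra\prod_{l'\ne l}f_{l'} .
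\]
It is at most $CN^{2\alpha}$ on $D(q_0,t^2/4)$. At $q_0$, every term except the first contains the small factor $f_1$. Hence $|\Phi(q_0)|\ge cL^{-d}N^{-3\alpha}$.

On the real cube of radius $t^2/8$ around $q_0$, approximate $\Phi$ within $N^{-10\alpha}$ by a Taylor polynomial of degree $C\log N$. Apply Markov's inequality near a maximum point of its modulus. We obtain a real cube of side $t^3$ on which $|\Phi|\ge cL^{-d}N^{-3\alpha}$.

Let $q=\omega n$, $n\in\cN$, lie in that cube. Pair \eqref{un} with $U_l$ and use \eqref{U}. Pairing \eqref{un} with $u_n^\pm$ shows also that $\la u_n^\pm,\psi_0\ra$ is real up to $O(L^{-\alpha/2})$. Together these give
\[
\Phi(\omega n)=(\chi_n-\chi_n')f_1f_2f_3f_4+O(N^{2\alpha}L^{-\alpha/2}).
\]
So $|\chi_n-\chi_n'|\ge\gamma$, and \eqref{differ} follows from \eqref{equi}.

\medskip\noindent\textbf{Step 4: Removal of hoppings.}
Fix $\omega$ and all $\xi_n$ other than the test variables. Consider all data $(\theta,\theta',E,\psi_0,\psi_0')$ with the following properties:
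\begin{itemize}
\item $\psi_0,\psi_0'$ lie in the unit ball of $\ell^2(\La_{2L})$;
\item $\theta+\omega m$ and $\theta'+\omega m$ are $j$-regular for $m\in\pm\cN+\La_{10L}$;
\item \eqref{differ} holds.
\end{itemize}
This set of data does not depend on the test variables. For each datum, independence shows that the event
\[
|Y_n-Y_n'|\le a_n\gamma\quad\text{for all }n\in\cN
\]
has probability at most $2^{-L^{d+1}}$. The set of data has an $M^{-\alpha}$-net of cardinality $\exp(CL^d\log M)$. On this set $Y_n$ is $N^{C\alpha}$-Lipschitz. Indeed $r^j$ is, because its quadratic form is at least $N^{-2\alpha}$, and the resolvent identity applies to the Neumann series in Lemma \ref{patch}. So, outside an event of probability $e^{-L}$, every datum has a site $n\in\cN$ with $|Y_n-Y_n'|\ge\frac12a_n\gamma$.

On $\ell^2(\La_M)\otimes\ell^2(\La_M)$ put $A=H_{\La_M}(\theta)\otimes1-1\otimes H_{\La_M}(\theta')$. Let $\mathcal B$ be the set of $(\theta,\theta')$ for which there are $n\in\cN$ and a unit vector $\Psi$ with
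\[
\|A\Psi\|\le2\delta,\qquad|\la\Psi,(\partial_{\xi_n}A)\Psi\ra|\ge M^{-\alpha/20}.
\]
The set $\mathcal B$ does not depend on $E$. By Lemma \ref{cross} in the variable $\xi_n$, its expected measure is at most $M^{C-\alpha/4+\alpha/10}$. So $\mes\mathcal B\le M^{-\alpha/10}$ outside an event of probability $M^{-1}$.

Remove both events. Let $(\theta,\theta')\in\mathcal R(E)^2$ satisfy \eqref{differ}, and take $\Psi=\psi\otimes\psi'$. Then $\|A\Psi\|\le2\delta$. By \eqref{Y}, for some $n\in\cN$,
\[
|\la\Psi,(\partial_{\xi_n}A)\Psi\ra|=a_n|c_n(\psi)-c_n(\psi')|\ge\tfrac14a_n^2\gamma\ge M^{-\alpha/20}.
\]
Thus $(\theta,\theta')\in\mathcal B$. For all the energies under consideration at once,
\[
\mes(\mathcal R(E)^2)\le N^{O(1)-\alpha/k}+M^{-\alpha/10}\le N^{-\alpha/(2k)} .
\]
This proves \eqref{goal}. We removed measure at most $CN_j^{-1}$ at step $j$, so Theorem \ref{ind} follows.\qed

\subsection{The proof of Theorem \ref{green}}
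Enlarge $I$ slightly within the admissible energies. Let $\Omega$ be the set retained in the proof of Theorem \ref{ind} and in \eqref{double} below.

Choose $j$ with $N_{j+1}^{-4\alpha}<\eta\le N_j^{-4\alpha}$, and let $X=\La_{N_{j+1}^{20}}$. By \eqref{mesR}, outside a set of $\theta$ of measure $N_j^{-\kappa\alpha/4}\le\eta^{\kappa/(16\rho)}$, all phases $\theta+\omega n$ with $n\in X$ are $j$-regular. By \eqref{reg}, $r^j$ is then a local inverse at the energy $E+i\eta$ as well. Lemma \ref{patch} gives a vector $u$ with
\[
\|u\|\le4\eta^{-1/4},\qquad\supp u\subset\La_{\eta^{-6\rho/\alpha}},\qquad\|(H-E-i\eta)u-\delta_0\|\le\eta^2 .
\]
Hence $\|G-u\|\le\eta$.\qed

\section{Localization}\label{sloc}
From now on, exponents $c,C$ may depend on the $C_i$, but still not on $\alpha$.

\begin{proof}[Proof of Theorem \ref{loc}]
Let $j\ge1$ and $N=N_j$. Let $\Theta(y)$ be the set of $\theta$ such that $\theta$ and $\theta+y$ both lie in $R_j(E)$ for some $E\in I$. Lemma \ref{tuples} with $p=2$ gives $\int\mes\Theta(y)\,dy\le N^{-\kappa\alpha/(3b)}$.

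Consider the set of $(\omega,y)$ such that $\sP_j$ holds and $\Theta(y)$ contains a cube of side $N^{-\kappa\alpha/(6b^2)}$. It has degree $N^C$ and measure at most $N^{-\kappa\alpha/(6b)}$. By Lemma \ref{elim} and (S2), outside a set of $\omega$ of measure $N^{-1}$,
\begin{equation}\label{double}
\mes\Theta(\omega n)\le N^{-c\alpha}\qquad\text{for }T_{j-1}\le|n|\le3T_j .
\end{equation}

Let $2T_{j-1}\le|n|<2T_j$. By \eqref{double}, outside a set of $\theta$ of measure $N^{-c\alpha/2}$, the following holds for every $E\in I$. For $m=0$ or for $m=n$, all sites of $m+\La_{N^{10}}$ have $j$-regular phases. For that $m$, Lemma \ref{patch} gives $u$ with $\|u\|\le4N^\alpha$ and $\|(H-E)u-\delta_m\|\le N^{-6\alpha}$. So $\|\mathbf 1_J(H)\delta_m\|\le5N^{-3\alpha}$ for any interval $J\ni E$ of length $N^{-4\alpha}$.

Partition $I$ into such intervals and group them according to $m$. We get $I=I_0\cup I_n$ with $\|\mathbf 1_{I_m}(H)\delta_m\|\le CN^{-\alpha}$ for $m=0,n$. Hence $|\la\delta_n,g(H)\delta_0\ra|\le CN^{-\alpha}$ whenever $|g|\le\mathbf 1_I$. Since $|n|\le2N^{\rho C_0}$, this proves \eqref{sdl}.

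By \eqref{sdl} and covariance, for a.e.\ $\theta$ and all $m$,
\[
\sum_n\la n\ra^{c\alpha/2}\sup_{|g|\le\mathbf 1_I}|\la\delta_n,g(H)\delta_m\ra|<\infty .
\]
So the orbit $e^{-isH}\mathbf 1_I(H)\delta_m$, $s\in\R$, is precompact, and the spectrum in $I$ is pure point by the RAGE theorem. The vectors $\mathbf 1_{\{E\}}(H)\delta_m$ span the eigenspaces and have the stated decay.
\end{proof}

\section{Regularity of the IDS}\label{sids}
\begin{proof}[Proof of Theorem \ref{ids}]
We have $\|\mathbf 1_{[E-\eta,E+\eta]}(H)\delta_0\|^2\le2\eta^2\|G\|^2$. So Theorem \ref{green} gives $\nu([E-\eta,E+\eta])\le2\eta+\eta^c$. The H\"older exponent does not depend on $\alpha$, and we use this below.

Suppose that $\nu$ charges a Lebesgue null subset of $I$. By Theorem \ref{loc} and measurable selection, on a set $S\subset\T^b$ of positive measure there are eigenvalues $E(\theta)$ in that null set with $\mathbf 1_{\{E(\theta)\}}(H(\theta))\delta_0\ne0$. Let $\psi_\theta$ be this vector, normalized. By Lusin's theorem we may shrink $S$ to a compact set on which $E(\theta)$ and $\psi_\theta$ are continuous and, uniformly,
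\[
|\psi_\theta(0)|\ge c_S>0,\qquad|\psi_\theta(n)|\le C_S\la n\ra^{-c\alpha/2}.
\]
The identity
\[
(E(\theta')-E(\theta))\la\psi_\theta,\psi_{\theta'}\ra=\la\psi_\theta,(H(\theta')-H(\theta))\psi_{\theta'}\ra
\]
shows that $E$ is uniformly differentiable along $S$, with continuous gradient $\la\psi_\theta,\nabla H\psi_\theta\ra$. Suppose a component of this gradient were non-zero on a set of positive measure. Then $E$ would be bi-Lipschitz on a set of positive length in a coordinate line, although $E(S)$ is null. So the gradient vanishes a.e.\ on $S$.

Let $N$ be large and $\eta=N^{-c\alpha/4}$. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H_{\La_N}(\theta)$. For a.e.\ $\theta\in S$, the normalized restriction $\psi$ of $\psi_\theta$ to $\La_N$ satisfies
\[
\|(H_{\La_N}-E(\theta))\psi\|\le\eta,\qquad|\la\psi,\nabla H\psi\ra|\le\eta .
\]
Choose $i$ with $|\lambda_i(\theta)-E(\theta)|\le\eta$. Apply Lemma \ref{cross} in each coordinate of $\theta$ to $H_{\La_N}\otimes1-1\otimes H_{\La_N}$, with $\gamma=\eta^{1/8}$ and $\Psi=\psi\otimes u$. Here $u$ is any unit eigenvector for $\lambda_i$. Outside a set of measure $N^C\eta^{1/4}$, we get $|\la u,\nabla Hu\ra|\le2\eta^{1/8}$. The function $\lambda_i$ is analytic off a closed null set, so there $|\nabla\lambda_i|\le2\eta^{1/8}$.

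Let $X_i$ be the set of points near which $\lambda_i$ is $C\eta^{1/8}$-Lipschitz in the chordal metric. It is semi-algebraic of degree $N^C$. We have shown that, for some $i$, the set
\[
S_i=\{\theta\in S\cap X_i:|\lambda_i(\theta)-E(\theta)|\le\eta\}
\]
has measure at least $N^{-d-1}$. By (S2), half of $S_i$ is covered by grid cubes of side $N^{-C}$ contained in $X_i$. One of these cubes meets $S_i$ in measure at least $N^{-C'}$, and $\lambda_i$ varies on it by at most $C\eta^{1/8}$. So an interval of length $C\eta^{1/8}$ has $\nu$-measure at least $c_S^2N^{-C'}$. For large $\alpha$ this contradicts the H\"older bound as $N\to\infty$.
\end{proof}

\section{Purely absolutely continuous spectrum}\label{sac}
\begin{proof}[Proof of Theorem \ref{ac}]
Let $U_l$ be multiplication by $e^{2\pi il\cdot(\theta+\omega n)}$, and let $(S_m\psi)(n)=\psi(n-m)$. Then
\[
H=\sum\hat v(l)U_l+\sum W(m)S_m,\qquad U_lS_m=e^{2\pi il\cdot\omega m}S_mU_l .
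\]
The same relations hold for $\tilde H(x)$, with $U_l$ a shift and $S_m$ multiplication by $e^{2\pi im\cdot(x+\omega^T\cdot)}$. Comparing the monomials $S_mU_l$ in the two representations, we find
\[
\int_{\T^d}e^{-2\pi in\cdot x}\la\delta_0,g(\tilde H(x))\delta_0\ra\,dx=\int_{\T^b}\la\delta_n,g(H(\theta))\delta_0\ra\,d\theta=:\int g\,d\nu_n
\]
for polynomials $g$, and hence for continuous $g$.

By Cauchy--Schwarz and covariance, $|\nu_n(B)|\le\nu(B)$. So each $\nu_n$ is a.c.\ on $I$ by Theorem \ref{ids}. By \eqref{sdl}, $\sum_n|\nu_n|(I)<\infty$. For $g$ supported in $I$, the continuous function $x\mapsto\la\delta_0,g(\tilde H(x))\delta_0\ra$ therefore equals its Fourier series everywhere. Thus, for every $x$, the spectral measure of $\delta_0$ equals $\sum_ne^{2\pi in\cdot x}\nu_n$ in the interior of the enlarged interval, and is a.c.\ there. Covariance gives the same for every $\delta_l$.

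By \eqref{dc}, both torus actions are minimal. Since $\nu_0=\nu$, the spectra of $H(\theta)$ and $\tilde H(x)$ all equal $\supp\nu$. If $I$ consists of curved energies, we are in the bulk case and $i_0=0$. For every $E\in I$ and $j\ge1$, Lemma \ref{select} and \eqref{phi} give a phase $\theta^*$ and a vector $\varphi$ with $\varphi(0)=1$ and $\|(H(\theta^*)-E)\varphi\|\le N_j^{-\alpha}$. So $E\in\supp\nu$.

The last assertion follows from Remark \ref{examples} with $I=[-2b-1,2b+1]$.
\end{proof}

\appendix
\section{}
\begin{proof}[Proof of Remark \ref{examples}]
In both examples the extrema are unique and non-degenerate. For the first one put $c_i=\cos2\pi\theta_i$. At a regular point, the curvature is a non-zero multiple of $\sum_i(1-c_i^2)\prod_{l\ne i}c_l$. If $0<|E|<2b$, take all $c_i=E/(2b)$. If $E=0$ and $b\ge3$, take $c_1=\dots=c_{b-1}=1/b$ and $c_b=-(b-1)/b$. The sum is then $\big(b(b-1)-\frac b{b-1}\big)\prod c_i\ne0$.

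In the second example the critical points are isolated, so every interior level set contains a regular arc. The arc is not a segment, because $v$ is non-constant on every line when $a_1\ne a_2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{elim}]
We use \cite[Lemma 9.9]{Bou05}; the parametrization theorem behind it is proved in \cite{BN}. It states the following. Let $S\subset[0,1]^b\times[0,1]^b$ be semi-algebraic in the usual sense, of degree $B$ and measure less than $\eta$, with $\log B\ll\log(1/\eta)$. Let $\epsilon>\eta^{1/(2b)}$. Then $S=S_1\cup S_2$, where:
\begin{itemize}
\item the projection of $S_1$ to the first factor has measure at most $B^C\epsilon$;
\item $S_2$ meets a $b$-plane in measure at most $B^C\epsilon^{-1}\eta^{1/(2b)}$, provided the coordinate vectors of the first factor have projections on that plane shorter than $\epsilon/100$.
\end{itemize}
If the restrictions on $\eta$ fail, the bound we want is trivial.

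Our sets are semi-algebraic in the usual sense in finitely many charts $\tan\pi(x-x_0)$. Pass to the $\eta$-neighborhood and replace $\tan$ by a polynomial that is $\eta$-close in $C^1$. This places $S$ in a usual semi-algebraic set of degree $B^C$ and measure $B^C\eta$ in the original coordinates.

Let $p=1$, and consider the sites $n$ whose largest coordinate is the $i$-th. Freeze all columns of $\omega$ except the $i$-th. Outside measure $\eta^{1/2}$ of the frozen columns, the slice of $S$ has measure at most $B^C\eta^{1/2}$. Apply the quoted lemma with $\epsilon=C/L_1$. The set $S_1$ costs $B^C/L_1$. For each $n$, the graph of $\omega\mapsto\omega n$ modulo $1$ lies in $CM_1^b$ planes of the required kind. So $S_2$ costs $(BM_1)^C\eta^c$ in total.

For $p>1$, let $S'$ be the set of $(\omega,y_1)$ whose fiber contains a cube of side $\eta^{1/(2bp)}$. Then $\mes S'\le\eta^{1/2}$, and the case $p=1$ applies to $S'$. For each $n_1$, the set
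\[
\{(\omega,y_2,\dots,y_p):(\omega,\omega n_1)\notin S',\ (\omega,\omega n_1,y_2,\dots,y_p)\in S\}
\]
has degree $(BM_1)^C$ and, by (S2), measure at most $B^C\eta^{1/(2bp)}$. Apply the case $p-1$ and sum over $n_1$.
\end{proof}

\end{document}
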